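\documentclass[11pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Symplectic 6-manifolds and regular contact forms on 2-connected 7-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be a 1-connected 6-manifold with torsion free homology, and let $e\in H^2(N)$ have positive cube. We show that the connected sum of $N$ with a suitable number of copies of $S^3\times S^3$ is homotopy equivalent to a symplectic manifold with symplectic class $e$. Thus a symplectic structure imposes no condition on the cubic form except that it be nonzero. We deduce which 2-connected 7-manifolds admit regular contact forms, up to connected sums with $S^3\times S^4$.

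\begin{description}
\item[2020 Mathematics subject classification:] 57R17 (53D35, 57S15)
\item[Key words and phrases:] circle actions, Boothby--Wang bundles, cubic forms, Donaldson submanifolds
\end{description}
\end{abstract}

\section{Introduction}

Manifolds are smooth, closed, connected and oriented, except where the context shows otherwise. Homology and cohomology have integer coefficients, and classes of top degree are identified with integers. A symplectic $6$--manifold $(N,\omega)$ is oriented by $\omega^3$. It is called \textsl{integral} if $[\omega]$ is an integral class.

\head{Definition 1.1.} A contact form is called \textsl{regular} if a constant multiple of its Reeb field generates a free circle action.

\head{Problem 1.2.} Which $2$--connected $7$--manifolds admit a regular contact form?

\medskip

By the theorem of Boothby and Wang \cite{BW}, the manifolds with regular contact forms are the circle bundles over integral symplectic manifolds $(N,\omega)$ with Euler class $[\omega]$. So Problem 1.2 has two parts: to find the free circle actions, and to decide whether the orbit space can be symplectic.

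The first part was settled by Jiang \cite{Ji}, with this application as a motivation, after the work of Duan and Liang \cite{DL} in dimension $5$. Other classes of manifolds have since been treated by Jiang and Su \cite{JS}, Xu \cite{Xu} and Reiser \cite{Re}.

The second part is a case of the existence problem for symplectic structures in dimension $6$. Gompf \cite{Go} realized all fundamental groups by symplectic $6$--manifolds, and Halic \cite{Ha} realized all admissible Chern numbers. Fine and Panov \cite{FP} showed that every even dimensional manifold receives a map of positive degree from a symplectic one. These constructions do not prescribe the cohomology ring. Eliashberg and Murphy \cite{EM} prescribe the manifold, but their forms have a conical singular point. The question which rings are the cohomology rings of symplectic manifolds goes back to Thurston \cite{Th} (see \cite{TO}). For a $1$--connected $6$--manifold with torsion free homology the ring amounts to the Betti number $b_3$ and the cubic form on $H^2$. The cubic forms of K\"ahler manifolds are restricted by Hodge theory \cite{OV}. Our main result shows that those of symplectic manifolds need only be nonzero.

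\head{Theorem 1.3.} Let $N$ be a $1$--connected $6$--manifold with torsion free homology, let $e\in H^2(N)$ satisfy $e^3>0$, and let $Q$ be a positive integer. For infinitely many $r$ there are a symplectic manifold $(N',\omega)$ and an orientation preserving homotopy equivalence $h:N'\to N\#_rS^3\times S^3$ such that
\[
[\omega]=h^*e,\qquad p_1(N')\equiv h^*p_1(N)\bmod Q .
\]

The congruence for $p_1$ is enough to control the diffeomorphism type of the circle bundle. As in \cite{Ji}, let $M_{l,k}$ be the $S^3$--bundle over $S^4$ with clutching function $u\mapsto(v\mapsto u^{l+k}vu^{-l})$, and let $\Sigma_m$ be the homotopy sphere $mM_{1,1}$.

\head{Theorem 1.4.} If a $2$--connected $7$--manifold $M$ admits a regular contact form, then $M$ admits a free circle action and $b_3(M)$ is even. Conversely, if these two conditions hold, then $M\#_{2r}S^3\times S^4$ admits a regular contact form for infinitely many $r$.

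\medskip

The contact form is allowed to induce either orientation. By \cite[Theorem 1.3]{Ji} the manifolds satisfying the two conditions are
\[
\#_{2s}S^3\times S^4\#M_{6(a+1)m,(a+1)k}\#\Sigma_{(1-a)m},
\]
where $a\in\{0,1\}$, $s\geq0$, $m,k\in\Z$ and $k\neq0$.

Both theorems are stable statements: we do not control $r$, and we control $p_1(N')$ only modulo $Q$. In particular we do not prove that $N\#_rS^3\times S^3$ itself is symplectic.

In Section 2 we realize the given cubic form on a sublattice of $H^2(V)$, where $V$ is a symplectic manifold with very large second Betti number. In Section 3 we introduce two surgeries which together remove the rest of $H^2(V)$. The theorems and some consequences are proved in Section 4.

\section{The cubic forms of the orbit spaces}

In this section all $6$--manifolds are $1$--connected with torsion free homology. To such a manifold $N$ one associates the system $(H,\mu,w,p)$, where
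\[
H=H^2(N),\quad \mu(x,x',x'')=xx'x'',\quad w=w_2(N)\in H/2H,\quad p(x)=p_1(N)x .
\]
We use the following results of Wall \cite{Wa} and Jupp \cite{Ju} (see also \cite{OV}).

\begin{quote}
(J1) A system occurs if and only if $\mu(W,W,W)\equiv p(W)\bmod 48$ for all $W\in H$ reducing to $w$.

(J2) If two manifolds have the same $b_3$, every isomorphism of their systems is induced by a diffeomorphism. An isomorphism which preserves $p$ only modulo $48$ is induced by a homotopy equivalence.
\end{quote}

\noindent For $W$ as in (J1), Wu's formula gives
\begin{equation}
\mu(x,x,z)+\mu(x,z,z)\equiv\mu(W,x,z)\bmod 2. \tag{2.1}
\end{equation}

Fix $H\neq0$ and $w$, and put $H^*=\mathrm{Hom}(H,\Z)$. Let $\mathcal A$ be the additive group of the pairs $(\mu,p)$ satisfying (J1). Choose a basis $g_0,\dots,g_b$ of $H$ such that $g_0$ reduces to $w$ if $w\ne0$. Put $c=g_0$ if $w\neq0$, and $c=2g_0$ if $w=0$.

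A \textsl{marking} of an almost complex $6$--manifold $V$ is a homomorphism $\varphi:H\to H^2(V)$ with $\varphi(c)\equiv c_1(V)\bmod 2$. For a marking we put
\begin{equation}
y=\tfrac12\bigl(c_1(V)-\varphi(c)\bigr),\quad \mu_\varphi=\varphi^*\mu_V,\quad p_\varphi(x)=\bigl(p_1(V)-24y^2\bigr)\varphi(x). \tag{2.2}
\end{equation}
The term $24y^2$ anticipates the surgery of Section 3.1. By (2.1) we have $w_2(V)y^2=0$, so $(\mu_\varphi,p_\varphi)\in\mathcal A$. Consider two operations on marked complex manifolds.

\medskip

a) Let $A\in H^*$ with $A(c)=2j$ even. Blow up a point, with exceptional class $E$, and replace $\varphi(x)$ by $\varphi(x)-A(x)E$. We have $E^3=1$ and $p_1E=4$, and $c_1$ changes by $-2E$. So $y$ changes by $(j-1)E$, and $(\mu_\varphi,p_\varphi)$ changes by
\begin{equation}
P(A)=\bigl(-A^3,\ (24(j-1)^2-4)A\bigr),\qquad A^3:=A\otimes A\otimes A. \tag{2.3}
\end{equation}
The same formula holds for a symplectic blow-up.

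b) Let $A,B\in H^*$ with $A(c)$ odd and $B(c)$ even. Perform a) with $B$. Then blow up a line in the exceptional plane, with exceptional class $E'$, and subtract $A(x)E'$ from the marking. The second blow-up changes $c_1$ by $-E'$, so the result is a marking. The line has normal bundle of degree $0$, and the marking takes the value $B(x)$ on it. Hence $\mu_\varphi$ changes in total by $-B^3-[A,B]$, where
\[
[A,B]=A\otimes A\otimes B+A\otimes B\otimes A+B\otimes A\otimes A .
\]

Both operations are connected sums with fixed manifolds, so the resulting increments of $(\mu_\varphi,p_\varphi)$ do not depend on $(V,\varphi)$.

\head{Lemma 2.1.} The increments of the operations a) and b) generate $\mathcal A$.

\head{Proof.} Let $(\mu,p)\in\mathcal A$, put $\mu_{ijk}=\mu(g_i,g_j,g_k)$, and let $A_0,\dots,A_b$ be the dual basis. We first reduce $\mu$ to zero.

Suppose that $w\neq0$. By (2.1) the entries $\mu_{000}$ and $\mu_{0ii}$ are even. All entries involving the index $0$ can therefore be cleared by the forms
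\[
(2A_0)^3-[A_0,2A_0]=2A_0^3,\quad [A_0,A_i],\quad [A_0+A_j,A_i]-[A_0,A_i]\qquad(i,j\geq1).
\]
After this, or from the start if $w=0$, (2.1) says that $\mu_{iij}\equiv\mu_{ijj}\bmod2$. The remaining entries are cleared in turn by the cubes $(A_i+A_j+A_k)^3$, $(A_i\pm A_j)^3$ and $A_i^3$, with positive indices if $w\ne0$.

If $\mu=0$, then (J1) says that $p=24A$ with $A(c)$ even. The group of such $A$ is generated by those with $A(c)=2$. For these, (2.3) gives
\[
P(A)+P(-A)=(0,-96A),\qquad 8P(A)-P(2A)=(0,-72A),
\]
and the difference is $(0,24A)$. $\square$

\head{Lemma 2.2.} Let $(\mu,p)\in\mathcal A$, let $e\in H$ be primitive with $\mu(e,e,e)>0$, and let $Q$ be a positive multiple of $6$. There is a symplectic manifold $(V,\omega)$ with a split injective marking $\varphi$ such that
\[
[\omega]=\varphi(e),\qquad \mu_\varphi=\mu,\qquad p_\varphi\equiv p\bmod Q .
\]

\head{Proof.} We first solve the problem modulo $Q$ on a projective manifold of large volume. Then we correct the cubic form by blowing up many balls.

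Let $S\subset\C P^3$ be a smooth surface of even degree with $b_2^+(S)>b$. Choose pairwise orthogonal classes $z_1,\dots,z_b\in H^2(S)$ of positive square which are orthogonal to the hyperplane class $h_1$. The manifold $S\times\C P^1$ is spin, so the zero map is a marking. By Lemma 2.1, every element of the finite group $\mathcal A/Q\mathcal A$ is a sum of increments. So there is an iterated blow-up $Z$ of $S\times\C P^1$ with a marking $\varphi_1$ such that
\[
(\mu_{\varphi_1},p_{\varphi_1})\equiv(\mu,p)\bmod Q .
\]
The values of $\varphi_1$ are combinations of exceptional classes. All exceptional divisors lie over points, so their products with the $z_i$ vanish.

Let $h_2$ be the positive generator of $H^2(\C P^1)$. The manifold $Z$ has an ample class which is a positive multiple of $h_1+h_2$ plus exceptional classes. Adding a large multiple of $2Q$ times this class to $\varphi_1(e)$, we get an ample class $a\equiv\varphi_1(e)\bmod 2Q$ with
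\begin{equation}
a^2z_i=0,\qquad az_i^2>0,\qquad az_iz_j=0\ \ (i\neq j),\qquad z_iz_jz_k=0. \tag{2.4}
\end{equation}
Extend $e$ to a basis $e,x_1,\dots,x_b$ of $H$. For positive $q\equiv1\bmod 2Q$ put
\[
\varphi_q(e)=qa,\qquad \varphi_q(x_i)=\varphi_1(x_i)+(q-1)z_i\qquad(q>1).
\]
Then $\varphi_q\equiv\varphi_1\bmod2Q$. Hence $\varphi_q$ is a marking, $p_{\varphi_q}\equiv p\bmod Q$, and the form $\theta_q=\mu_{\varphi_q}-\mu$ is divisible by $Q$.

We claim that for large $q$
\begin{equation}
\theta_q=B_1^3+\dots+B_m^3,\qquad B_i(e)=1, \tag{2.5}
\end{equation}
where the $B_i$ generate $H^*$. Regard a symmetric trilinear form $\theta$ as a linear functional on the polynomials of degree at most $3$ in $t=(t_1,\dots,t_b)$, by
\[
1\mapsto\theta(e,e,e),\quad t_i\mapsto\theta(e,e,x_i),\quad t_it_j\mapsto\theta(e,x_i,x_j),\quad t_it_jt_k\mapsto\theta(x_i,x_j,x_k).
\]
The cubes $B^3$ with $B(e)=1$ become the evaluations $\mathrm{ev}_t$ at the points $t\in\Z^b$.

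For each $i$ choose a symmetric probability measure on $\Z$ of variance $az_i^2/a^3$, with finite support containing $\{-3,\dots,3\}$. A convex combination of the point mass at $0$ and the uniform measure on a long interval will do. Let $m_t$ be the weights of $a^3$ times the product of these measures. By (2.4),
\[
\theta_q=\sum_t6\lfloor q^3m_t/6\rfloor\,\mathrm{ev}_t+\rho,
\]
where $\rho$ is $O(q^2)$ and divisible by $6$. In particular $\rho$ is integral on the polynomials $\binom t\alpha=\prod\binom{t_i}{\alpha_i}$ with $|\alpha|\le3$. The basis dual to these polynomials consists of the iterated forward differences at $0$. So $\rho$ is an integral combination of the $\mathrm{ev}_t$ with $t\in\{0,1,2,3\}^b$, with coefficients $O(q^2)$. Since $m_t>0$ at all these points, each of them occurs in $\theta_q$ with a positive coefficient for large $q$. This proves the claim.

Evaluating (2.5) on $(e,e,e)$ gives
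\[
m=q^3a^3-\mu(e,e,e)<q^3a^3 .
\]
Fix a K\"ahler form $\omega_a$ in the class $a$. We apply the packing stability theorem of Buse and Hind \cite{BH}: for a closed symplectic manifold with rational class there is an $m_0$ such that, for $m\ge m_0$, the volume is the only obstruction to embedding $m$ disjoint equal balls. Hence, for large $q$, the manifold $(Z,q\omega_a)$ contains $m$ disjoint closed balls of capacity $1$. Let $(V,\omega)$ be the symplectic blow-up of these balls, and put
\[
\varphi(x)=\varphi_q(x)-\sum B_i(x)E_i .
\]
Then $[\omega]=qa-\sum E_i=\varphi(e)$ and $\mu_\varphi=\mu$. The marking is split injective because the $B_i$ generate $H^*$. Finally, by (2.3) and (2.5),
\[
p_\varphi(x)-p_{\varphi_q}(x)=6\theta_q(c,c,x)-24\theta_q(c,e,x)+20\theta_q(e,e,x)\equiv0\bmod Q.\quad\square
\]

\section{Two surgeries on symplectic 6--manifolds}

The first surgery replaces the normal discs of a symplectic hypersurface by tori with one hole. It changes $c_1$ but not $H_2$. The second uses the new handles to kill classes in $H_2$ which are represented by Lagrangian spheres in the hypersurface.

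By a \textsl{Lagrangian pair} in a symplectic $4$--manifold we mean two Lagrangian spheres which meet transversally in a single point. The following lemma supplies the hypersurfaces. We prove it at the end of the section.

\head{Lemma 3.1.} Let $(V,\omega)$ be a $1$--connected integral symplectic $6$--manifold and let $y\in H^2(V)$. For all large $d$ there are symplectic submanifolds $C^2\subset D^4\subset V$ such that

\begin{quote}
i) $D$ is dual to $\ell=d[\omega]+y$, $C$ is dual to $\ell|_D$, and $\ell^3>0$;

ii) $C$ is connected, $D$ is $1$--connected, and $H_2(D)\to H_2(V)$ is onto.
\end{quote}

\noindent Suppose that $y=0$, and that $[\omega]$ and $c_1(V)$ vanish on given classes $\alpha_1,\dots,\alpha_n\in H_2(V)$. Then one can also arrange that

\begin{quote}
iii) $D\setminus C$ contains disjoint Lagrangian pairs $(\Lambda_i,\Lambda_i')$ with $[\Lambda_i]=\alpha_i$.
\end{quote}

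\subsection{Surgery along a hypersurface}

The surgery is modelled on the passage from $\C P^3$ to a sextic $u^2+v^3=f(x_0,x_1,x_2)$ in the weighted projective space $\mathbb P(1,1,1,2,3)$. The virtual bundle $L^2+L^3-L-L^6$ which appears in it is familiar from the equivariant maps of degree one of Meyerhoff and Petrie \cite{MP}.

\head{Lemma 3.2.} Let $C\subset D\subset V$ satisfy i) and ii) of Lemma 3.1, and let $K\subset D\setminus C$ be compact. There are a $1$--connected symplectic manifold $(V',\omega')$ and a map $\pi:V'\to V$ of degree one such that

\begin{quote}
i) $\pi$ is an isomorphism on $H_2$, and $[\omega']=\pi^*[\omega]$;

ii) $c_1(V')=\pi^*(c_1(V)-2\ell)$ and $p_1(V')=\pi^*(p_1(V)-24\ell^2)$;

iii) $\chi(V')\leq\chi(V)-2\chi(D)+4$;

iv) $V'$ contains a symplectic product $U\times F$, where $U$ is a neighborhood of $K$ in $D$ and $F$ is a torus with one hole, and $\pi|_{U\times\mathrm{pt}}$ is homotopic to the inclusion.
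\end{quote}

\head{Proof.} Let $\nu$ be the normal bundle of $D$, a complex line bundle with $c_1(\nu)=\ell|_D$.

\medskip

Step 1. \textsl{A section of $\nu^6$.} Give $C$ a complex structure. The degree $\ell^3$ of $\nu|_C$ is positive. Taking a sixth root of the bundle of a reduced divisor of degree $6\ell^3$, we get a holomorphic structure on $\nu|_C$ and a holomorphic section $t$ of $\nu^6|_C$ with simple zeros.

Identify a closed tubular neighborhood $R$ of $C$ in $D$ with a disc bundle in $\nu|_C$, so that the fibres are $\omega$--orthogonal to $C$. Take $R$ so small that it misses $K$ and that $\omega$ tames its complex structure. The bundle $\nu$ has a section $s$ which vanishes only on $C$ and equals the tautological section $\zeta$ on $R$. Put
\[
\sigma=s^6-\varepsilon_0\beta_0t,
\]
where $\beta_0$ is a cut-off function which is $1$ near $C$ and is supported inside $R$. For small $\varepsilon_0>0$ the section $\sigma$ is transverse to zero. Its zero set is the holomorphic curve
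\[
\Delta=\{\zeta^6=\varepsilon_0t\}\subset R,
\]
which is therefore symplectic. The covering $\Delta\to C$ is totally ramified at the zeros of $t$. So $\Delta$ is connected and $\pi_1(\Delta)\to\pi_1(C)$ is onto.

We claim that every local system $\mathcal H$ on $D\setminus\Delta$ which is trivial on $D\setminus R$ satisfies
\begin{equation}
H^i_c(D\setminus\Delta;\mathcal H)=0\quad\text{for } i\le1. \tag{3.1}
\end{equation}
The group $H^i_c(D\setminus R;\mathcal H)$ is $H^i(D,C)$ with constant coefficients, and vanishes for $i\leq1$. It remains to treat $R\setminus\Delta$. For this it suffices to show that $\pi_1(\partial T_\Delta)\to\pi_1(R\setminus\Delta)$ is onto, where $T_\Delta$ is a tubular neighborhood of $\Delta$.

The fundamental group of a generic fibre of $R\setminus\Delta\to C$ has normal image in $\pi_1(R\setminus\Delta)$. This image is generated by one meridian of $\Delta$, because over a small disc around a zero of $t$ the curve $\Delta$ is an unknotted disc. Hence the kernel of $\pi_1(R\setminus\Delta)\to\pi_1(C)$, which is normally generated by a meridian, is generated by it. The group $\pi_1(\partial T_\Delta)$ contains the meridian and maps onto $\pi_1(C)$. This proves (3.1).

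\medskip

Step 2. \textsl{The construction.} Choose a unitary connection on $\nu$ for which $s$ is parallel and of unit length near $K$. Choose a compatible almost complex structure on $D$ for which $\nabla\sigma$ is complex linear along $\Delta$. Then
\begin{equation}
|\bar\partial\sigma|\leq\mathrm{const}\cdot|\sigma|\quad\text{on }D. \tag{3.2}
\end{equation}

Let the circle act on $\C$, with coordinate $z$, by the weight $1$, and on $\C^2$, with coordinates $(u,v)$, by the weights $(3,2)$. Up to a common factor, the moment maps are $|z|^2$ and $m=3|u|^2+2|v|^2$. Minimal coupling gives closed $2$--forms on the associated bundles $\nu$ and $\mathcal E=\nu^3\oplus\nu^2$. They restrict to $\omega|_D$ on the zero sections and are symplectic near them. For small $\varepsilon$, the disc bundle $\{|z|^2\le\varepsilon\}\subset\nu$ is symplectomorphic to a neighborhood of $D$ in $V$. Let $V_0$ be the closure of its complement.

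The map
\[
re^{i\vartheta}\mapsto(\rho^3e^{3i\vartheta},-\rho^2e^{2i\vartheta}),\qquad 3\rho^6+2\rho^4=r^2,
\]
is an equivariant diffeomorphism of $\C\setminus0$ onto the punctured cusp $u^2+v^3=0$. It preserves the moment maps, so it is symplectic. It therefore induces an embedding $\nu\setminus D\to\mathcal E$ which preserves the coupling forms.

We now smooth the cusps. Let $\beta(m)$ be a cut-off function which is $1$ for $m\le\varepsilon/2$ and $0$ near $m=\varepsilon$. Consider the section
\[
G=u^2+v^3-\delta\beta\sigma
\]
of the pull-back of $\nu^6$ to $\mathcal E$, and put $X=\{G=0,\ m\le\varepsilon\}$.

The connection defines an almost complex structure on $\mathcal E$ which is compatible with the coupling form along the zero section, and for which $u^2+v^3$ is holomorphic. At the points of $X$ with $m\le\varepsilon/2$, the estimate (3.2) gives
\[
|\bar\partial G|\le\mathrm{const}\cdot\delta|\sigma|=\mathrm{const}\cdot|u^2+v^3|\le\mathrm{const}\cdot\sqrt\varepsilon\,(|u|+|v|^2)\le\mathrm{const}\cdot\sqrt\varepsilon\,|\partial G|,
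\]
with constants independent of $\varepsilon$ and $\delta$. Moreover $\partial G\neq0$ there, since at $u=v=0$ we have $\sigma=0$ and $\partial G=-\delta\,\partial\sigma$. So we can fix $\varepsilon$ such that this part of $X$ is a symplectic submanifold for all $\delta>0$. The rest of $X$ converges smoothly to the bundle of cusps as $\delta\to0$, so it is symplectic for small $\delta$. Put
\[
V'=V_0\cup X .
\]
Let $\pi$ be the identity on $V_0$, extended by a map over $D$ from $X$ to the disc bundle.

The fibre of $X\to D$ over a point of $\Delta$ is the cusp, which is contractible. Over $D\setminus\Delta$ the map is a bundle whose fibre is the Milnor fibre $F$ of the cusp, a torus with one hole. This bundle is trivial over $D\setminus R$, where $\sigma=s^6$. Near $K$ it is a symplectic product, because $s$ is parallel there. This shows iv). Also $\chi(V')=\chi(V)-2\chi(D)+2\chi(\Delta)$, which shows iii).

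\medskip

Step 3. \textsl{Homotopy and homology.} The group $\pi_1(X)$ is generated by the images of $\pi_1(F)$ and $\pi_1(\partial X)$. The first image is trivial, because a Milnor fibre close to a singular fibre retracts into a ball in $X$. Since $\partial X$ is a circle bundle over the $1$--connected manifold $D$, the second image is generated by $\partial F$ and is trivial too. By van Kampen's theorem $\pi_1(V')=\pi_1(V)=1$.

Take coefficients in any field, and let $\mathcal H$ be the local system formed by the groups $H^1(F)$. By excision and the Leray spectral sequence of the proper map $X\to D$, the relative cohomology of $\pi$ is
\[
H^i(V,V')\cong H^i(D,X)\cong H_c^{i-2}(D\setminus\Delta;\mathcal H).
\]
This vanishes for $i\le3$ by (3.1). Hence $H_2(V')\cong H_2(V)$ and $H_2(X)\cong H_2(D)$ integrally, and $H_2(X)\to H_2(V')$ is onto. On $X$ the form $\omega'$ is cohomologous to the pull-back of $\omega|_D$. This shows i).

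\medskip

Step 4. \textsl{The tangent bundle.} Let $L\to V$ be the line bundle with $c_1(L)=\ell$. It is the pull-back of $\nu$ over the disc bundle, and is trivialized over $V_0$ by a section extending $z$. Put $\xi=L^2+L^3-L-L^6$. We show that
\begin{equation}
TV'\cong\pi^*(TV+\xi) \tag{3.3}
\end{equation}
as stable complex bundles. Over $V_0$ such an isomorphism comes from the trivialization of $L$. Over $X$ one comes from
\[
TX\oplus\nu^6\cong TD\oplus\nu^3\oplus\nu^2,\qquad TV|_D=TD\oplus\nu .
\]
On the circle bundle $\partial X$ the powers of $\nu$ are canonically trivial. There both isomorphisms are the identity on $TD$, and on the other summands they are induced by equivariant isomorphisms over a single free orbit. So they differ by a constant invertible complex matrix, and can be glued after a homotopy. This proves (3.3). Now ii) follows from $2+3-1-6=-2$ and $4+9-1-36=-24$. $\square$

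\subsection{Twisting along Lagrangian spheres}

The second surgery is an analogue, for a Lagrangian $S^2\times S^1$, of Luttinger's surgery on a Lagrangian torus \cite{Lu}.

\head{Lemma 3.3.} Let $(V,\omega)$ be a $1$--connected symplectic $6$--manifold containing a symplectic product $U\times F$, where $F$ is a torus with one hole. Let $(\Lambda_i,\Lambda'_i)$, $1\le i\le n$, be disjoint Lagrangian pairs in $U$. Then there is a $1$--connected symplectic manifold $(V'',\omega'')$ with
\[
\chi(V'')=\chi(V),\qquad H_2(V'')\cong H_2(V)/\langle[\Lambda_1],\dots,[\Lambda_n]\rangle .
\]
The dual inclusion $H^2(V'')\subset H^2(V)$ preserves the symplectic class, the class $c_1$, the cubic form and the linear form $p$.

\head{Proof.} Let $T_i\subset U$ be small disjoint disc cotangent neighborhoods of the $\Lambda_i$. Let $\tau$ be the product of the symplectic Dehn twists along the $\Lambda_i$, supported inside the $T_i$ (see \cite{Se}). Choose a nonseparating simple closed curve $\gamma\subset F$. Cut $V$ along the hypersurfaces $T_i\times\gamma$ and glue back by $\tau\times\mathrm{id}$. This replaces $U\times F$ by a flat symplectic bundle over $F$, and changes nothing outside a compact subset of its interior. The result is a symplectic manifold $V''$ with the same Euler characteristic.

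Collapsing each $T_i\times\{f\}$, $f\in\gamma$, to a point gives the same space $Y$ from $V$ and from $V''$. Up to homotopy, $Y$ is obtained from either manifold by attaching a copy of $D^3\times\gamma$ along each $\Lambda_i\times\gamma$. So $\pi_1(V'')=\pi_1(Y)=\pi_1(V)$, and
\[
H_2(V)/\langle[\Lambda_i]\rangle\cong H_2(Y)\cong H_2(V'')/\langle[\Lambda_i]\rangle .
\]
Transport $\Lambda_i'$ around a loop in $F$ which meets $\gamma$ once. This shows that in $V''$ the class $[\Lambda_i']$ equals $\tau_*[\Lambda_i']=[\Lambda_i']\pm[\Lambda_i]$. So $[\Lambda_i]=0$ in $V''$, and $H_2(V'')\cong H_2(Y)$.

The manifolds $V$ and $V''$ share the complement $O$ of the sets $T_i\times\gamma$. By general position every class in $H_2(Y)$ is represented by a surface in $O$. Hence the symplectic classes and the first Chern classes correspond. A class $x\in H^2(Y)$ vanishes near the circles $Y\setminus O$, so it is dual, in both manifolds, to the same closed $4$--dimensional submanifold of $O$. The numbers $xx'x''$ and $p_1x$ are computed on this submanifold, so they agree. $\square$

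\head{Proof of Lemma 3.1.} We use the construction of Donaldson \cite{Do} in the form given by Auroux \cite{Au}. Rescale $\omega$ so that there is a Hermitian line bundle $\mathcal L$ with curvature $-i\omega$. Choose a compatible almost complex structure $J$, with metric $g$, and measure all norms in the metric $d\cdot g$. For a fixed Hermitian bundle $E$, sections $s_d$ of $E\otimes\mathcal L^d$ are called \textsl{asymptotically holomorphic} if they are bounded in $C^2$ and $\bar\partial s_d$ is $O(d^{-1/2})$ in $C^1$.

By \cite[Theorem 2]{Au}, given such sections and $\varepsilon>0$, there are, for large $d$, asymptotically holomorphic sections within $C^1$--distance $\varepsilon$ of them which are transverse to zero uniformly in $d$. Their zero sets are symplectic. By \cite[Proposition 2]{Au}, the inclusion of such a zero set of dimension $2j$ is $j$--connected.

Let $E$ be the line bundle with $c_1(E)=y$, and start with asymptotically holomorphic sections $s_d,t_d$ of $E\otimes\mathcal L^d$. Apply the theorem first to $s_d$. Then apply it to the pair, with a perturbation so small that the first section stays uniformly transverse. The resulting sections define
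\[
D=\{\tilde s_d=0\},\qquad C=\{\tilde s_d=\tilde t_d=0\},
\]
and i), ii) hold. To obtain iii) we choose $J$, $s_d$ and $t_d$ suitably, adapting the sections concentrated on isotropic submanifolds of Auroux, Gayet and Mohsen \cite{AGM}. The construction is local, so we describe it for one class $\alpha=\alpha_i$.

The class $\alpha$ is represented by an embedded sphere on which $\omega$ is exact and $TV$ is a trivial complex bundle. As $TS^2\otimes\C$ is trivial, there is an isotropic monomorphism $TS^2\to TV$. It is homotopic to the differential of the embedding, because the Stiefel manifold $V_2(\R^6)$ is $3$--connected. By Gromov's $h$--principle for subcritical isotropic embeddings \cite[12.4.1]{ElM}, $\alpha$ is represented by an embedded isotropic sphere $\Lambda$. Its symplectic normal bundle is trivial, since $c_1(\alpha)=0$.

Take a Darboux chart $\C^2\times\C$ in which $\Lambda=\R^2\times0$. Inside it choose an isotropic sphere $\Lambda'$ which equals $i\R^2\times0$ near the origin. By general position we may assume that $\Lambda'$ meets $\Lambda$ only at the origin, and that the configurations for different $i$ are disjoint. By the isotropic neighborhood theorem, $\Gamma=\Lambda\cup\Lambda'$ has a neighborhood $P\times B$, where $P$ is a plumbing of two disc cotangent bundles of $S^2$, and $B\subset\C$ is a disc with coordinate $z$. Take $J$ to be a product on $P\times B$, standard on $B$ and near the double point.

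Since $\Gamma$ is isotropic and simply connected, $\mathcal L|_\Gamma$ has a parallel unit section $\lambda$. Let $r$ be the distance from $\Lambda$ in $P$. Extend $\lambda|_\Lambda$ by parallel transport along normal geodesics to a section $\lambda_1$. The section $\psi=e^{-r^2/2}\lambda_1$ is holomorphic in the flat model $\R^2\subset\C^2$, so in general $\bar\partial\psi=O(r^2)$. Hence $\psi^d$, cut off outside a small fixed neighborhood of $\Lambda$, is asymptotically holomorphic on $P$. On $\Lambda$ it equals $\lambda^d$. On $\Lambda'$ it is a nonnegative multiple of $\lambda^d$, because near the double point $\Lambda'$ is a union of normal geodesics.

Define $\psi'$ in the same way from $\Lambda'$. Using the radial gauge on $B$ and a cut-off in $z$, put
\[
t_d=(\psi^d+\psi'^d)\,e^{-d|z|^2/4},\qquad s_d=\zeta\,t_d,\qquad\text{where }\zeta=\sqrt d\,z .
\]
These sections are asymptotically holomorphic, and $|t_d|\geq1$ on $\Gamma$. So $|t_d|\ge1/2$ on the $\rho$--neighborhood of $\Gamma$, for some $\rho>0$ independent of $d$.

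Take the perturbations of size $\varepsilon\ll\rho$. Then $C$ misses this neighborhood, and there $\tilde s_d/t_d=\zeta+O(\varepsilon)$ in $C^1$. So $D$ contains a graph $\zeta=f(x)$ over the $\rho/2$--neighborhood of $\Gamma$ in $P$, where $f$ is $O(\varepsilon)$ in $C^1$. On this graph the rescaled symplectic form is that of $P$ plus $f^*\omega_{\C}$. The form $f^*\omega_{\C}$ and its primitive $\frac i4(f\,\mathrm d\bar f-\bar f\,\mathrm df)$ are $O(\varepsilon^2)$. Hence Moser's vector field is $O(\varepsilon^2)$, and its flow exists near $\Gamma$ up to time $1$. This gives a symplectic embedding of a neighborhood of $\Gamma\subset P$ into $D\setminus C$ which is homotopic in $V$ to the inclusion. The image of $\Gamma$ is the required Lagrangian pair. $\square$

\section{Proof of Theorems 1.3 and 1.4 and applications}

\head{Proof of Theorem 1.3.} Since $\omega$ can be rescaled, we may assume that $e$ is primitive. We may also assume that $48$ divides $Q$. Let $(H,\mu,w,p)$ be the system of $N$. Let $(V,\omega,\varphi)$ be given by Lemma 2.2, and let $y$ be as in (2.2). Choose a basis $\alpha_1,\dots,\alpha_n$ of the kernel of the surjection $H_2(V)\to H^*$ dual to $\varphi$.

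Apply Lemmas 3.1 and 3.2 with $\ell=d_1[\omega]+y$, where $d_1$ is a large multiple of $Q$. We get a symplectic manifold $V_1$, whose second homology we identify with that of $V$. Its symplectic class is $\varphi(e)$, and
\[
c_1(V_1)=c_1(V)-2y-2d_1[\omega]=\varphi(c-2d_1e).
\]
Both classes vanish on the $\alpha_i$.

We can therefore apply Lemma 3.1 to $V_1$ with $\ell=d_2\varphi(e)$, where $d_2$ is a large multiple of $Q$, and obtain Lagrangian pairs for the $\alpha_i$. Apply Lemma 3.2 with $K$ the union of these pairs, and then Lemma 3.3. The result is a $1$--connected symplectic manifold $N'$ with $H_2(N')\cong H^*$. Its homology is thus torsion free, and $H^2(N')=H$. Its symplectic class is $e$, its cubic form is $\mu$, and $c_1(N')=c-2(d_1+d_2)e$ reduces to $w$. Moreover
\begin{align*}
p_1(N')x&=\bigl(p_1(V)-24(d_1[\omega]+y)^2-24d_2^2[\omega]^2\bigr)\varphi(x)\\
&\equiv p_\varphi(x)\equiv p(x)\bmod Q .
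\end{align*}

By adjunction, the hypersurface used in the second step has Euler characteristic $d_2^3e^3+O(d_2^2)$. So $\chi(N')\to-\infty$ as $d_2\to\infty$, by Lemma 3.2 iii). Hence $b_3(N')=b_3(N)+2r$ with $r$ arbitrarily large, and (J2) gives the homotopy equivalence. $\square$

\medskip

Write $N_e$ for the circle bundle over $N$ with Euler class $e$.

\head{Lemma 4.1.} Let $N$ be a $1$--connected $6$--manifold with torsion free homology. Let $e\in H^2(N)$ be primitive, and suppose that multiplication by $e$ is injective on $H^2(N)$. There is a positive integer $Q$ such that, for every $r$ and every orientation preserving homotopy equivalence $h:N'\to N\#_rS^3\times S^3$ which preserves $p_1$ modulo $Q$, there is a diffeomorphism
\[
N'_{h^*e}\cong N_e\#_{2r}S^3\times S^4 .
\]

\head{Proof.} We use simply connected surgery, as in \cite{MM}. Let $W$ be the disc bundle bounded by the $1$--connected manifold $N_e$, and let $T=W/N_e$. For $f\in[T,G/O]$ let $\xi_f$ be the underlying stable bundle. We choose signs so that a normal map adds $\xi_f$ to the tangent bundle.

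The map $G/O\to BSO$ is a rational equivalence, and $H^4(T)\cong H^2(N)\to H^4(N)$ is multiplication by $e$. Hence the homomorphism
\[
[T,G/O]\to H^4(N),\qquad f\mapsto p_1(\xi_f)|_N,
\]
has image of finite index $n_0$. Put $Q=56n_0$. Identifying cohomology groups by $h$, we can write
\[
p_1(N')-p_1(N)=p_1(\xi_f)|_N\quad\text{with } f=56f_0 .
\]

The Kervaire obstruction is additive in the normal invariant, so it vanishes on $f|_N$. Thus $f|_N$ is the normal invariant of a homotopy equivalence $N''\to N$. By (J2) there is a diffeomorphism $N'\cong N''\#_rS^3\times S^3$ preserving $e$. It follows that $N'_{h^*e}\cong N''_e\#_{2r}S^3\times S^4$, by \cite[Section 2]{JS} (see also \cite[Section 4]{Ji}). It remains to show that $N''_e\cong N_e$.

The class $mf_0$ is represented by a normal map to $W$ which is the identity on the boundary. In terms of Hirzebruch's class $\mathbf L$, its surgery obstruction is
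\[
s(m)=\tfrac18\bigl\langle\mathbf L(W)(\mathbf L(\xi_{f_0})^m-1),[W,N_e]\bigr\rangle .
\]
This is an integer valued polynomial of degree at most $2$ with $s(0)=0$. Hence $28$ divides $s(56)$. The normal map for $f$ is normally bordant, as a map of pairs, to the homotopy equivalence of disc bundles induced by $N''\to N$. On the boundary we get a normal bordism from the identity of $N_e$ to $N''_e\to N_e$, with obstruction $\pm s(56)$. Therefore $N''_e\cong N_e\#\Sigma_{\pm s(56)}\cong N_e$. $\square$

\medskip

Theorem 1.3, Lemma 4.1 and the Boothby--Wang construction give the following result. If $e^3<0$, we first reverse the orientation.

\head{Corollary 4.2.} Let $N$ and $e$ be as in Lemma 4.1, with $e^3\neq0$. Then $N_e\#_{2r}S^3\times S^4$ admits a regular contact form for infinitely many $r$. $\square$

\head{Proof of Theorem 1.4.} Let the circle act freely on $M$, with orbit space $N$ and Euler class $e$. Then $N$ is $1$--connected with $H_2(N)\cong\Z$, so its homology is torsion free, and $e$ generates $H^2(N)$. The Gysin sequence gives
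\[
H^4(M)\cong\Z/e^3\Z\oplus H^3(N).
\]
Since $b_3(N)$ is even, $b_3(M)$ is even if and only if $e^3\neq0$. For the action defined by a regular contact form, $e$ is a symplectic class, so $e^3\ne0$. The converse is Corollary 4.2. $\square$

\medskip

Theorem 1.3 answers Thurston's question for the even part of the cohomology of $1$--connected $6$--manifolds.

\head{Corollary 4.3.} Every nonzero cubic form of a $1$--connected $6$--manifold with torsion free homology is the cubic form of a $1$--connected symplectic $6$--manifold. Over $\Q$, every nonzero cubic form on a finite dimensional vector space occurs, and any vector of positive cube can be taken as the symplectic class.

\head{Proof.} A nonzero cubic form takes a positive value, so the first statement follows from Theorem 1.3. For the second, choose a lattice $H$ on which the trilinear form takes values in $6\Z$. Then $(H,\mu,0,0)$ satisfies (J1). Apply Theorem 1.3 to a positive multiple of the given vector, and rescale. $\square$

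\medskip

For example, for all $n\ge1$ and $b\ge0$ the manifold
\[
\#_n\C P^3\#_bS^2\times S^4\#_rS^3\times S^3
\]
is homotopy equivalent to a symplectic manifold for infinitely many $r$. If $b>0$, no class on it has the hard Lefschetz property.

Finally, $\Sigma_m\#_{2r}S^3\times S^4$ admits a free circle action if and only if $\Sigma_m$ does \cite{Ji,Xu}, and these spheres were found by Montgomery and Yang (see \cite[Corollary 4.1]{Ji}). Theorem 1.4 gives a contact version of their list.

\head{Corollary 4.4.} The manifold $\Sigma_m\#_sS^3\times S^4$ admits a regular contact form for some $s$ if and only if
\[
m\equiv0,4,6,8,10,14,18,20,22\text{ or }24\bmod 28.\quad\square
\]

\end{document}
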